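\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{The}{Theorem}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\res}{res}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title{Lawson's minimal surfaces and their accessory parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
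We show that every Lawson surface $\xi_{k-1,l-1}$ of genus at least two has a Fuchsian DPW potential which is holomorphic in the spectral parameter on the whole punctured closed unit disc. Its two accessory parameters form the only symmetric solution of the monodromy problem, and the only solution of least area. We determine both of them from an obstacle problem on a moduli space of parabolic bundles.
\end{abstract}

\maketitle

\section{Introduction}

The surfaces $\xi_{k-1,l-1}$ of Lawson \cite{L} are the basic examples of closed embedded minimal surfaces of higher genus in $S^3$. They come from a Plateau problem and are known only implicitly. Minimal tori, in contrast, are described completely by holomorphic data \cite{PS,Hi,Bo}.

The method of Dorfmeister, Pedit and Wu \cite{DPW} offers such data in higher genus. It encodes a surface in a potential, a meromorphic connection form depending on a spectral parameter $\zeta$. The surface closes up if the holonomy is unitary for $|\zeta|=1$ and trivial for $\zeta=\pm1$. To pose this monodromy problem directly, one needs the potential on the whole disc $0<|\zeta|\le1$.

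S.~Heller \cite{He1} proved that $\xi_{2,1}$ has a potential for small $\zeta$. He computed it up to two unknown functions of $\zeta$, the accessory parameters, and proposed to determine them from the symmetries and the unitarity of the holonomy. His potential has apparent singularities and does not extend to the whole unit circle. It was studied further in \cite{He2}, and numerically in \cite{HS}. Fuchsian potentials are now known for all Lawson surfaces \cite{Ma,BHS,HH1}, again for small $\zeta$; see \cite[Section 2]{HH2} for a recent account. They continue meromorphically, but might have poles in the unit disc. To our knowledge, potentials on the closed unit disc have been obtained only by perturbation from infinite genus. This was done for fixed $k$ and large $l$ in \cite{HHT}, and for $\xi_{g,1}$ with $g\ge3$ in \cite{CHHT}, by computer assisted estimates. These results do not cover genus two, and they give only local uniqueness.

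We treat all $k,l\geq 2$ with $(k-1)(l-1)\ge2$ at once, using an explicit Fuchsian system \eqref{eta} with two parameters $u$ and $a$. We prove that the Lawson surface has a potential of this form on the whole punctured closed unit disc, and that $u(\zeta)$ is univalent there (Theorem \ref{existence}). We then determine the accessory parameters. The function $u$ is the Riemann map of a domain given by an obstacle problem, and $a$ is obtained from the gradient of the solution (Theorem \ref{obstacle}). Finally, we show that the monodromy problem has no other symmetric solution, and no other solution of the same or smaller area (Theorem \ref{uniqueness}).

Section 2 recalls the associated family of flat connections. In Section 3 we prove an eigenvalue estimate for the Lawson surfaces, and we relate small eigenvalues of the Laplacian to the holomorphic structures of the family. Section 4 applies the estimate to the holonomy and introduces the Fuchsian systems. The three theorems are proved in Section 5.

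\section{Minimal surfaces in $S^3$}

Let $f\colon M\to S^3$ be a conformal minimal immersion of a compact Riemann surface of genus at least two. Denote its metric by $e^{2\phi}|dz|^2$, its area by $A$ and its principal curvatures by $\pm\kappa$. The Gauss curvature is $1-\kappa^2$, so $\int\kappa^2>A$.

Let $K$ be the canonical bundle and $S$ the spin bundle of $f$. We give $e^\phi dz$ length one and identify $\bar K$ with $K^{-1}$. Let
\[D'\colon\Gamma(K^j)\to\Gamma(K^{j+1}),\qquad D''\colon\Gamma(K^j)\to\Gamma(K^{j-1})\]
be twice the $(1,0)$- and $(0,1)$-parts of the Levi-Civita connection. On functions, $D'D''=D''D'=\Delta$. We normalize the Hopf differential $Q\in H^0(K^2)$ so that $\Im Q$ is the second fundamental form. Then $|Q|=\kappa$.

The associated family $\nabla^\zeta=\nabla+\zeta^{-1}\Phi-\zeta\Phi^*$ consists of flat $\SL(2,\C)$-connections on $V=S^{-1}\oplus S$, see \cite{Hi,He1}. Twice their $(1,0)$- and $(0,1)$-parts are
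\begin{equation}\label{family}
D'+\mat{0&\zeta^{-1}\\Q&0},\qquad D''-\mat{0&\bar Q\\ \zeta&0},
\end{equation}
and $A=2i\int\tr(\Phi\wedge\Phi^*)$. The adjoint of $\nabla^\zeta$ is $\nabla^{1/\bar\zeta}$. The connections $\nabla^{\pm1}$ are trivial, and $f$ is the gauge between them. Conversely, a flat family of this shape comes from a minimal immersion if $\nabla^{\pm1}$ are trivial and $\Phi$ is nilpotent and nowhere zero. Up to a constant diagonal gauge, changing the sign of $Q$ is the same as changing the sign of $\zeta$.

For $\zeta\in\C$ we write $V^\zeta$ for $V$ with the holomorphic structure in \eqref{family}. A homomorphism $g=\left(\begin{smallmatrix}g_1&b\\c&g_2\end{smallmatrix}\right)\colon V^\zeta\to V^{\zeta'}$ is holomorphic if and only if
\begin{equation}\label{hol}
\begin{aligned}
D''g_1&=\bar Qc-\zeta b,& D''b&=\bar Q(g_2-g_1),\\
D''g_2&=\zeta'b-\bar Qc,\qquad& D''c&=\zeta'g_1-\zeta g_2.
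\end{aligned}
\end{equation}
It is parallel if and only if in addition
\begin{equation}\label{par}
\begin{aligned}
D'g_1&=Qb-c/\zeta',\qquad& D'b&=g_1/\zeta-g_2/\zeta',\\
D'g_2&=c/\zeta-Qb,& D'c&=Q(g_2-g_1).
\end{aligned}
\end{equation}

For complex functions we put
\[E(h)=\int|\nabla h|^2,\qquad \cA(h)=\int|\Delta h|^2-2E(h),\qquad
\cB(h)=\int\kappa^{-2}|\Delta h|^2-2E(h).\]
Commuting $D'$ and $D''$ on $K$ gives the Bochner formula
\begin{equation}\label{bochner}
\int|D'D'h|^2=\cA(h)+2\int\kappa^2|D'h|^2.
\end{equation}
The same formula holds with $D''$ in place of $D'$.

\begin{Lem}\label{forms}
Let $p,q,x,y$ be smooth functions.
\begin{enumerate}
\item If $D''p=\bar QD'q$ or $D'p=QD''q$, then $\cB(p)=\cA(q)$.
\item If $\Delta q=y$, then $4\cA(q)\le\cA(y)$. If $\Delta p=\kappa^2x$, then $4\cB(p)\le\cB(x)$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) In the first case $\Delta p=\bar QD'D'q$ and $E(p)=\int\kappa^2|D'q|^2$, so the claim is \eqref{bochner}. The second case is the complex conjugate of the first.

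(2) Expand $q$ in orthonormal eigenfunctions of $-\Delta$, with eigenvalues $\mu_j$. Then $\cA(q)=\sum\mu_j(\mu_j-2)|q_j|^2$, and therefore
\begin{equation}\label{gain}
\cA(y)-4\cA(q)=\sum\mu_j(\mu_j+2)(\mu_j-2)^2|q_j|^2\geq0.
\end{equation}
For $\cB$ use the eigenfunctions of $-\Delta h=\nu\kappa^2h$ in $L^2(\kappa^2dA)$ in the same way.
\end{proof}

\section{The Lawson surfaces}

\subsection{Construction and symmetries}
Fix $k,l\ge2$ with $(k-1)(l-1)\ge2$, and put $\theta_1=\frac\pi{2k}$, $\theta_2=\frac\pi{2l}$. In $S^3\subset\C^2$, join each of the points $(e^{\pm i\theta_1},0)$ to each of the points $(0,e^{\pm i\theta_2})$ by a shortest geodesic. We use the following facts from \cite{L} and \cite[Section 3]{KW2}. The resulting quadrilateral bounds a unique disc $\Sigma$ of least area. This disc lies in the tetrahedron $\{|\arg x_j|\le\theta_j,\ j=1,2\}$, and it is invariant under
\[\gamma_1(x_1,x_2)=(\bar x_1,x_2),\qquad\gamma_2(x_1,x_2)=(x_1,\bar x_2).\]
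Repeated half-turns about its edges produce the embedded minimal surface $M=\xi_{k-1,l-1}$ of genus $(k-1)(l-1)$. We write $f=(f_1,f_2)$ for the embedding.

One of the half-turns is $\gamma_0(x_1,x_2)=(e^{2i\theta_1}\bar x_1,e^{2i\theta_2}\bar x_2)$. Let $G$ be the group generated by $\gamma_0,\gamma_1,\gamma_2$. The rotations $(\gamma_0\gamma_1)^2$ and $(\gamma_0\gamma_2)^2$ generate a normal subgroup $\Lambda=\Z_k\times\Z_l$. The word \emph{invariant} always refers to $\Lambda$ unless another group is named.

The quotient $M/\Lambda$ is the double of $\Sigma$. Mapping $\Sigma$ conformally to the unit disc, we obtain a quotient map $z\colon M\to\CP^1$ under which $\gamma_0,\gamma_1,\gamma_2$ act by $1/\bar z,\ \bar z,\ -\bar z$. It is branched over the four points $p$ with $p^4=1$, with local degrees $n_{\pm1}=k$ and $n_{\pm i}=l$. The maps $\sigma=\gamma_1\gamma_2$ and $\tau=\gamma_0\gamma_1$ act by $-z$ and $1/z$.

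Let $T\subset\Sigma$ be the triangle over the first quadrant, and let $e_j$ be its side fixed by $\gamma_j$. Its vertices are the centre $O$ of $\Sigma$ and the points $P_j=e_0\cap e_j$, $j=1,2$. The angle at $P_j$ is $\theta_j$.

There are no nonzero invariant holomorphic $1$-forms or vector fields on $M$. The invariant holomorphic quadratic differentials are the multiples of $dz^2/(z^4-1)$. We call a conformal minimal immersion of $M$ \emph{symmetric} if its metric is $G$-invariant and $Q$ is an imaginary multiple of this differential. Then
\[\sigma^*Q=Q,\qquad\tau^*Q=-Q,\qquad\gamma_0^*Q=\bar Q.\]
The Lawson embedding is symmetric, because $Q$ is real along the geodesic $e_0$.

For a symmetric immersion, Serre duality gives the following facts about invariant sections.
\begin{itemize}
\item Every section of $K$ is of the form $D'h$, and every section of $K^{-1}$ is of the form $D''h$. The function $h$ is unique up to a constant.
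\item The equation $D''c=y$ has a solution $c\in\Gamma(K)$ if and only if $\int y=0$.
\item The equation $D''b=\bar Qx$ has a solution $b\in\Gamma(K^{-1})$ if and only if $\int\kappa^2x=0$.
\end{itemize}
The solutions $b$ and $c$ are unique.

\subsection{An eigenvalue estimate}
The arguments of this subsection follow ideas of Choe and Soret \cite{CS} and of Kapouleas and Wiygul \cite{KW1}.

\begin{Lem}\label{sides}
Let $M$ carry a $G$-invariant conformal metric, and let $U>0$ be smooth and $G$-invariant. Suppose that $I_U(h)=\int_T(|\nabla h|^2-U|h|^2)$ is nonnegative whenever $h\in H^1(T)$ vanishes on at least one side of $T$. Then every invariant function satisfies $E(h)\ge\min_{t\in\C}\int U|h-t|^2$.
\end{Lem}
\begin{proof}
Otherwise $-\Delta h=\mu Uh$ has a real invariant solution $h\neq0$ with $0<\mu<1$. Since $G/\Lambda=\Z_2^3$, we may assume that $h$ is even or odd under each $\gamma_j$. Then $I_U(h)<0$, so $h$ is even under all three.

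Choose a component of $\{h>0\}$ and a component of $\{h<0\}$ in $T$. They cannot both meet all three sides, since together with the exterior of $T$ this would give a planar $K_{3,3}$. Restrict $h$ to a component that misses a side and extend it by zero. The new function has $I_U<0$, a contradiction.
\end{proof}

\begin{Pro}\label{indexone}
On the Lawson surface every invariant function satisfies
\begin{equation}\label{index}
E(h)\ge2\min_{t\in\C}\int(1+\kappa^2)|h-t|^2.
\end{equation}
In particular, the nonzero invariant eigenvalues of $-\Delta$ and of $-\kappa^{-2}\Delta$ exceed $2$, so $\cA$ and $\cB$ are positive on nonconstant invariant functions.
\end{Pro}
\begin{proof}
We apply Lemma \ref{sides} with $U=2+2\kappa^2$. For the side $e_0$, the hypothesis is the stability of $\Sigma$.

Along $e_0$ write $f=(e^{i\theta_1}\cos s,e^{i\theta_2}\sin s)$ with $0\le s\le\frac\pi2$. As $\Sigma$ lies in the tetrahedron, its outer conormal is $(c_1ie^{i\theta_1},c_2ie^{i\theta_2})$ with $c_1,c_2\ge0$. Hence one of the two unit normal fields $N$ equals $(c_2ie^{i\theta_1},-c_1ie^{i\theta_2})$ on $e_0$. The Jacobi field $j=\langle N,(if_1,0)\rangle$ therefore equals $c_2\cos s\ge0$ on $e_0$. It is odd under $\gamma_1$ and even under $\gamma_0$ and $\gamma_2$. It is not identically zero, because $M$ has no Killing field.

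The function $h=\min(j,0)$ on $T$ vanishes on $e_0\cup e_1$ and has $I_U(h)=0$. By stability, its even extension to $\Sigma$ is a Jacobi field. This field is nonpositive and has interior zeros, so it vanishes. Thus $j\ge0$ on $T$. Consequently $j$ is a first eigenfunction of $I_U$ with Dirichlet condition on $e_1$ and Neumann condition on the other sides. This proves the hypothesis for $e_1$. For $e_2$ use $-\langle N,(0,if_2)\rangle$.
\end{proof}

\subsection{The holomorphic structures}
The symmetries act naturally on $\End(V)$ and on $W=V\otimes S^{-1}=K^{-1}\oplus\underline\C$. Invariance and pull-backs refer to these actions. We write $W^\zeta=V^\zeta\otimes S^{-1}$. For a symmetric immersion, \eqref{family} gives
\begin{equation}\label{pull}
\tau^*W^\zeta\cong W^{-\zeta},\qquad\overline{\gamma_0^*W^\zeta}\cong W^{\bar\zeta}.
\end{equation}

\begin{Pro}\label{nosection}
For the Lawson surface and $|\zeta|\le2$, the bundle $W^\zeta$ has no nonzero invariant holomorphic section.
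\end{Pro}
\begin{proof}
A section $(b,h)$ satisfies $D''b=\bar Qh$ and $D''h=\zeta b$. In particular $\int\kappa^2h=0$. If $h$ is constant, it follows that $h=0$ and $b=0$. Otherwise let $h_0$ be the mean value of $h$. We apply \eqref{bochner}, then $\int|\Delta h+2(h-h_0)|^2\ge0$, and then \eqref{index}:
\[|\zeta|^2\int\kappa^2|h|^2=\int|D''D''h|^2>\cA(h)\ge2E(h)-4\int|h-h_0|^2\ge4\int\kappa^2|h|^2.\qedhere\]
\end{proof}

The first part of the next result will be used for existence, and the second for uniqueness.

\begin{Pro}\label{opposite}
Consider a symmetric immersion of $M$.
\begin{enumerate}
\item If all nonzero invariant eigenvalues of $-\Delta$ exceed $2$, then for $0<|\zeta|\le1$ there is no nonzero invariant holomorphic map $V^\zeta\to V^{-\zeta}$.
\item If $-\Delta$ has a $\sigma$-odd invariant eigenfunction with eigenvalue less than $2$, then for some $0<|\zeta|\le1$ there is such a map which is $\sigma$-odd.
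\end{enumerate}
\end{Pro}
\begin{proof}
Put $x=g_2-g_1$ and $y=g_1+g_2$. For $\zeta'=-\zeta$, the equations \eqref{hol} become
\begin{equation}\label{xy}
D''c=-\zeta y,\quad D''x=-2\bar Qc,\quad D''b=\bar Qx,\quad D''y=-2\zeta b.
\end{equation}
Define an operator $R$ on invariant functions $y$ of mean zero by solving, in this order,
\[D''c=y,\quad D''x=2\bar Qc,\quad D''b=\bar Qx,\quad D''(Ry)=2b,\]
with the normalizations $\int\kappa^2x=0$ and $\int Ry=0$. For $\zeta\neq0$, the nonzero invariant solutions of \eqref{xy} correspond to the eigenfunctions of $R$ with eigenvalue $-\zeta^{-2}$.

In the definition of $R$, write $c=D'q$ and $Qb=D'p$. Then
\[\Delta q=y,\quad D''x=\bar QD'(2q),\quad\Delta p=\kappa^2x,\quad D'(2p)=QD''(Ry).\]
Lemma \ref{forms} now gives
\begin{equation}\label{contraction}
\cA(Ry)=4\cB(p)\le\cB(x)=4\cA(q)\le\cA(y).
\end{equation}

In case (1), $\cA$ is positive definite, and by \eqref{gain} the last inequality is strict for $y\neq0$. So all eigenvalues of $R$ have modulus less than one.

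In case (2), restrict $R$ to the $\sigma$-odd invariant functions of class $H^2$. It is compact, because it gains derivatives. The given eigenfunction $y$ satisfies $\cA(R^ny)\le\cA(y)<0$, so $R^ny$ does not tend to zero. Hence the spectral radius of $R$ is at least one, and $R$ has an eigenvalue of modulus at least one.
\end{proof}

\section{The holonomy of the Lawson surfaces}

\subsection{Equivalent and unitary holonomies}
The functions $p$ and $q$ below play the role of the position and normal test functions in the stability theory of CMC surfaces \cite{BCE}.

\begin{Pro}\label{holonomy}
The associated family of the Lawson surface has the following properties.
\begin{enumerate}
\item For distinct $\zeta,\zeta'\in S^1$ there is no nonzero invariant holomorphic map $V^\zeta\to V^{\zeta'}$.
\item For $\zeta\in\C^*\setminus S^1$, the connection $\nabla^\zeta$ has no invariant parallel hermitian metric.
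\end{enumerate}
\end{Pro}
\begin{proof}
A holomorphic map between flat unitary bundles over $M$ is parallel. A parallel metric is a positive hermitian parallel map $V^\zeta\to V^{\zeta'}$ with $\zeta'=1/\bar\zeta$. In both cases we therefore consider an invariant solution $g$ of \eqref{hol} and \eqref{par}.

Write $\zeta=\epsilon r$ and $\zeta'=\epsilon/r$ with $|\epsilon|=1$. Here $r^2\neq1$, with $|r|=1$ in case (1) and $r>0$ in case (2). Put
\[C=\tfrac12(r+r^{-1}),\quad s=\tfrac12(r-r^{-1}),\quad q=g_1+g_2,\quad p=r^{-1}g_1+rg_2.\]
The equations give
\begin{gather}
D''q=-2\epsilon sb,\qquad D'q=-2\bar\epsilon sc,\qquad D''p=\epsilon\bar QD'q,\label{first}\\
\Delta q=2(Cp-q),\qquad\Delta p=2\kappa^2(Cq-p).\label{second}
\end{gather}
The constant $C$ is real. Integration by parts shows that every real solution of \eqref{second} satisfies
\begin{equation}\label{AB}
\cA(q)=\cB(p)=-2CE(p,q),
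\end{equation}
where $E(p,q)=\int\langle\nabla p,\nabla q\rangle$.

(1) Here $|C|<1$. Take a real invariant solution of \eqref{second}, and put $x=Cq-p$ and $y=Cp-q$. Then $\int\kappa^2x=\int y=0$. For $h=p\pm q$ and every constant $t$ we get
\[E(h)=-2\int(h-t)(\kappa^2x\pm y).\]
The Cauchy--Schwarz inequality and \eqref{index} yield
\[E(p\pm q)\le2\int(\kappa^2x^2+y^2)=E(p)+E(q)-2CE(p,q).\]
Thus $|E(p,q)|\le|C|\,|E(p,q)|$, so $E(p,q)=0$. By \eqref{AB} and Proposition \ref{indexone}, $p$ and $q$ are constant, and by \eqref{second} they vanish. Applying this to real and imaginary parts gives $g_1=g_2=0$. Then $g=0$ by \eqref{first}.

(2) Here $C>1$ and $s^2=C^2-1$, and $p,q$ are real. Choose a real orthonormal basis of invariant eigenfunctions of $-\Delta$, each of them even or odd under $\tau$. Write the eigenvalues as $2+2t_j$, so that $t_0=-1$ and $t_j>0$ for $j\ge1$. By \eqref{second}, the coefficients of $p$ and $q$ satisfy $Cp_j=-t_jq_j$. In what follows, $\sum$ runs over $j\ge1$, and $\sum^+$ over the $\tau$-even eigenfunctions among these.

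Since $g$ is positive definite,
\[|\nabla q|^2=4s^2|b|^2<4s^2g_1g_2=2Cpq-p^2-q^2.\]
Integrating, we obtain
\begin{equation}\label{lower}
s^2p_0^2>\sum(3+4t_j+C^{-2}t_j^2)\,q_j^2.
\end{equation}

We now derive the opposite inequality. The $\tau$-even and $\tau$-odd parts $(p^\pm,q^\pm)$ solve \eqref{second} separately. As $\tau^*Q=-Q$, equation \eqref{first} gives $D''p^-=\epsilon\bar QD'q^+$. By Lemma \ref{forms} and \eqref{AB}, we get $\cA(q^+)=\cB(p^-)=\cA(q^-)$. This means
\begin{equation}\label{half}
2\sum\nolimits^+t_j(t_j+1)q_j^2=\sum t_j(t_j+1)q_j^2.
\end{equation}
The function $x=Cq^+-p^+$ satisfies
\[(\Delta+2+2\kappa^2)x=2s^2p^+,\qquad\int\kappa^2x=0,\qquad\Big(\int x\Big)^2=s^4p_0^2A.\]
Since $\int(1+\kappa^2)\ge2A$, inequality \eqref{index} for $x$ gives $\int xp^+\le\frac12s^2p_0^2$. On the other hand, $\int xp^+=s^2p_0^2-\sum^+(t_j+C^{-2}t_j^2)q_j^2$. Together with \eqref{half} this yields
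\[s^2p_0^2\le2\sum\nolimits^+(t_j+C^{-2}t_j^2)q_j^2\le\sum(3t_j+C^{-2}t_j^2)q_j^2,\]
which contradicts \eqref{lower}.
\end{proof}

\subsection{Fuchsian systems on the $4$-punctured sphere}
We need the correspondence between equivariant and parabolic bundles \cite{Bi,Ma} in an explicit form.

Let $\ell=(\ell_p)_{p^4=1}$ be four lines in $\C^2$. Define a bundle $W_\ell\to M$ as follows. Its holomorphic sections are the $\C^2$-valued meromorphic functions which vanish over $z=\infty$, and whose only poles are simple poles over the points $p$, with residue in $\ell_p$. Multiplication by $(z^4-1)\partial_z$ identifies $\det W_\ell$ with $K^{-1}$. Put $V_\ell=W_\ell\otimes S$, where $S$ is the spin bundle of the Lawson surface.

The standard basis of $\C^2$, multiplied by $\sqrt{dz/(z^4-1)}$, is a unimodular holomorphic frame $B$ of $V_\ell$ away from the branch points. It is defined up to sign. Near a point over $p$, write $z-p=w^{n_p}$, and choose $H_p\in\SL(2,\C)$ with first column in $\ell_p$. Then
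\begin{equation}\label{frame}
F=B\,H_p\diag(w^{-1/2},w^{1/2})
\end{equation}
is a holomorphic frame across the branch point.

\begin{Lem}\label{correspondence}
\leavevmode
\begin{enumerate}
\item In the frame $B$, the invariant holomorphic $\SL(2,\C)$-connections on $V_\ell$ are the trace-free systems $d+\sum_p\eta_p\frac{dz}{z-p}$ such that $\sum\eta_p=0$ and $\eta_p$ acts on $\ell_p$ by $\frac1{2n_p}$.
\item The invariant holomorphic maps $V_\ell\to V_{\ell'}$ are the constant matrices which map each $\ell_p$ into $\ell'_p$.
\item For the Lawson surface and $|\zeta|\le2$, there are invariant unimodular isomorphisms $V^\zeta\cong V_{\ell(\zeta)}$, holomorphic in $\zeta$, under which $\sigma$ acts on constant vectors by $\diag(-1,1)$.
\end{enumerate}
\end{Lem}
\begin{proof}
In the frame $B$, the entries of an invariant map or connection descend to $\CP^1$. Passing from $BH_p$ to $F$ multiplies the upper right entry by $w$ and the lower left entry by $w^{-1}$. For a connection it also adds $\diag(-\frac12,\frac12)\frac{dw}w$. Since $n_p\ge2$, this gives (1) and (2).

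For (3), note that near a branch point $W^\zeta$ has a holomorphic frame $(s_1,s_2)$ on which the stabilizer acts as on $(\partial_w,1)$. The invariant holomorphic sections thus form a rank two bundle on $\CP^1$, generated near $p$ by $ws_1$ and $s_2$. Its determinant consists of the vector fields that vanish at the four points $p$, and so has degree $-2$. By Proposition \ref{nosection} the bundle has no sections. Hence it is $\mathcal O(-1)\oplus\mathcal O(-1)$.

The invariant sections with at most simple poles over $z=\infty$ therefore form a space of dimension two. As the kernel of a holomorphic family of elliptic operators, it depends holomorphically on $\zeta$. Evaluation at $O$ identifies it with $K^{-1}_O\oplus\C\cong\C^2$, on which $\sigma$ acts by $\diag(-1,1)$. Let $\ell_p(\zeta)$ be the line of sections that vanish over $p$. Then $W^\zeta=W_{\ell(\zeta)}$.
\end{proof}

For $u\in\C^*$, write $V_u$ and $W_u$ for the bundles given by
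\[\ell_{\pm1}=\C\mat{1\\ \pm1},\qquad\ell_{\pm i}=\C\mat{1\\ \pm u}.\]
Put $\alpha=\frac1{2k}$ and $\beta=\frac1{2l}$. If a system in Lemma \ref{correspondence} is $\sigma$-invariant, then $\eta_{-p}$ arises from $\eta_p$ by changing the off-diagonal signs. So $\eta_1$ and $\eta_i$ have opposite diagonals. The $\sigma$-invariant systems on $V_u$ are therefore exactly $d+\eta_{u,a}$ with $a\in\C$, where
\begin{equation}\label{eta}
\eta_{u,a}=\mat{\dfrac{4az}{z^4-1}&\dfrac{2(\alpha-a)}{z^2-1}+\dfrac{2i(\beta+a)}{u(z^2+1)}\\[3mm]
\dfrac{2(\alpha+a)}{z^2-1}+\dfrac{2iu(\beta-a)}{z^2+1}&-\dfrac{4az}{z^4-1}}dz.
\end{equation}
With $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ we have
\begin{equation}\label{etasym}
\tau^*\eta_{u,a}=\eta_{-u,a},\qquad\overline{\gamma_0^*\eta_{u,a}}=\eta_{\bar u,\bar a},\qquad J\eta_{u,a}J=\eta_{1/u,-a}.
\end{equation}
By Lemma \ref{correspondence}, the invariant holomorphic maps $V_u\to V_{u'}$ are
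\begin{equation}\label{homs}
c_1\mathrm{Id}+c_2J\qquad\text{with}\quad c_1(u-u')=c_2(uu'-1)=0.
\end{equation}
The form $\Psi=\partial_a\eta_{u,a}$ is a holomorphic section of $K\otimes\End(V_u)$. For $u=i$ it equals $\frac{4dz}{z^4-1}\left(\begin{smallmatrix}z&-1\\z^2&-z\end{smallmatrix}\right)$, which is nilpotent and nowhere zero on $M$.

The positivity in the next lemma reflects the fact that $\rho$ is the density of the natural K\"ahler form on the moduli space, compare \cite{MT}. We give a proof in order to fix the constant.

\begin{Lem}\label{unitary}
For each $u\in\C^*$ there is exactly one $a=a^\circ(u)$ such that $d+\eta_{u,a}$ has unitarizable holonomy. This system has a unique $\sigma$-invariant parallel metric of determinant one. The metric and $a^\circ$ are real analytic in $u$, and
\[\rho(u):=\frac{8kl}u\,\frac{\partial a^\circ}{\partial\bar u}>0.\]
Moreover, if a smooth family $V_{u(t)}$ is identified with a fixed smooth $\SL(2,\C)$-bundle, then its holomorphic structures satisfy
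\begin{equation}\label{residue}
\int_M\tr(\Psi\wedge\dot{\bar\partial})=4\pi i\,kl\,\frac{\dot u}u.
\end{equation}
\end{Lem}
\begin{proof}
A line subbundle $L\subset\mathcal O\oplus\mathcal O$ has parabolic degree $\deg L+\sum_p\pm\frac1{2n_p}$, with the plus sign where $L_p=\ell_p$. Since $2\alpha+2\beta<1$, this is negative unless $u=\pm1$ and $L=\ell_1$ or $L=\ell_{-1}$. In that case the two lines have parabolic degree zero and are exchanged by $\sigma$. The parabolic bundle on $\CP^1/\sigma$ is thus always stable. By \cite{MS,Biq}, a stable parabolic bundle of degree zero carries a unique compatible flat unitary connection, which is irreducible and depends real analytically on the bundle. There is no second value of $a$, since a holomorphic bundle on $M$ carries at most one flat unitary connection.

To prove \eqref{residue}, differentiate $\bar\partial B=0$. This gives $\dot{\bar\partial}=-\bar\partial(\dot BB^{-1})$, so the integrand equals $d\tr(\Psi\dot BB^{-1})$ away from the branch points. Take $H_p=\left(\begin{smallmatrix}1&0\\m_p&1\end{smallmatrix}\right)$ in \eqref{frame}, where $m_p$ is the slope of $\ell_p$. Then
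\[\dot BB^{-1}=\dot FF^{-1}-B\dot H_pH_p^{-1}B^{-1},\]
and the first term is smooth. By Stokes' theorem the integral equals $2\pi i\,kl\sum_p\dot m_p\,\partial_a(\eta_p)_{12}$. The points $\pm1$ contribute nothing to this sum, and each of the points $\pm i$ contributes $\dot u/u$.

Finally, write the unitary connections $\nabla(u)$ in a unitary gauge. As \eqref{eta} is holomorphic in $(u,a)$, the form $\partial_{\bar u}\nabla$ equals $(\partial_{\bar u}a^\circ)\Psi$ up to a $d^\nabla$-exact form. Also $\partial_u\nabla=-(\partial_{\bar u}\nabla)^*$. Hence \eqref{residue} gives
\[4\pi kl=u\,\overline{\partial_{\bar u}a^\circ}\cdot i\int\tr(\Psi\wedge\Psi^*).\]
The last factor is positive, so $\rho>0$.
\end{proof}

\section{A DPW potential for the Lawson surfaces}

Let $\D$ be the open unit disc in the $\zeta$-plane.

\begin{Def}
A \emph{solution of the monodromy problem} is a pair of functions $(u,a)$ on a neighbourhood of $\overline\D$ such that
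\begin{itemize}
\item $u$ is holomorphic and nowhere zero, and $u(0)=i$;
\item $a$ has a simple pole at $0$ and is holomorphic elsewhere;
\item $d+\eta_{u(\zeta),a(\zeta)}$ has unitarizable holonomy for $|\zeta|=1$;
\item $u(1)=1$ and $u(-1)=-1$.
\end{itemize}
The solution is \emph{symmetric} if $u(-\zeta)=-1/u(\zeta)$ and $\overline{u(\bar\zeta)}=1/u(\zeta)$.
\end{Def}

The value $u(0)=i$ makes the residue at $\zeta=0$ nilpotent. The values at $\pm1$ are the closing conditions.

\subsection{Existence}

\begin{The}\label{existence}
Let $k,l\geq2$ with $(k-1)(l-1)\ge2$, and let $\nabla^\zeta$ be the associated family of $\xi_{k-1,l-1}$, with a suitable choice of the unit normal. There are a symmetric solution $(u,a)$ of the monodromy problem and a unimodular gauge $B_\zeta$ such that
\[\nabla^\zeta\cdot B_\zeta=d+z^*\eta_{u(\zeta),a(\zeta)}\qquad\text{for all }0<|\zeta|\le1.\]
The gauge is defined up to sign away from the branch points, and it is holomorphic in $\zeta$ on a neighbourhood of $\overline\D$. The function $u$ is injective on $\overline\D$ and maps $\D$ into the upper half plane. For $0<|\zeta|<1$ the holonomy of $d+\eta_{u(\zeta),a(\zeta)}$ is not unitarizable.
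\end{The}
\begin{proof}
Let $m_p(\zeta)\in\CP^1$ be the slope of the line $\ell_p(\zeta)$ from Lemma \ref{correspondence}. Then $m_{-p}=-m_p$.

For $\zeta=0$, the subbundle $K^{-1}\subset W$ is holomorphic. It defines a $\sigma$-invariant subbundle $\mathcal O(-2)\subset\mathcal O(-1)\oplus\mathcal O(-1)$, which contains the lines $\ell_p$ and has slope zero at $z=0$. Its slope is therefore $cz$ with $c\neq0$, and $m_p(0)=cp$.

Now let $0<|\zeta|\le1$. If $\ell_i=\ell_{-i}$, then $\tau^*W_\ell\cong W_\ell$. If $\ell_1=\ell_{-1}$, the same holds with $\sigma\tau$ in place of $\tau$. In both cases \eqref{pull} gives $V^\zeta\cong V^{-\zeta}$, which contradicts Propositions \ref{indexone} and \ref{opposite}. So $m_1$ and $m_i$ omit $0$ and $\infty$ on $\overline\D$.

A diagonal gauge, holomorphic in $\zeta$, now identifies $V^\zeta$ with $V_{u(\zeta)}$, where $u=m_i/m_1$ and $u(0)=i$. In the frame $B$, the connection $\nabla^\zeta$ takes the form \eqref{eta}. The function $a$ has a simple pole at $0$ because $\Phi\ne0$. For $|\zeta|=1$, the metric of $V$ is invariant and parallel, so the holonomy is unitarizable. For $0<|\zeta|<1$ it is not. Indeed, a parallel metric on the punctured sphere would pull back to an invariant parallel metric on $V$, which Proposition \ref{holonomy} excludes.

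By \eqref{pull} and \eqref{homs},
\[u(-\zeta)=-u(\zeta)^{\pm1},\qquad\overline{u(\bar\zeta)}=u(\zeta)^{\pm1}.\]
By analyticity, each relation holds identically for one choice of the exponent. As $u(0)=i$, both exponents are $-1$.

Since $\nabla^1$ is trivial, $\Lambda$ acts by rotations on the three-dimensional space of parallel sections of $\mathfrak{su}(V)$. The group is abelian, and the stabilizer of a suitable branch point acts with order at least three. So there is a fixed vector. It is a trace-free invariant endomorphism of $V_{u(1)}$, and \eqref{homs} gives $u(1)=\pm1$. After reversing the normal if necessary, $u(1)=1$ and $u(-1)=-1$.

By Proposition \ref{holonomy} and \eqref{homs}, we have $u(\zeta')\neq u(\zeta)^{\pm1}$ for distinct $\zeta,\zeta'\in S^1$. In particular $u$ is injective on $S^1$. By the argument principle it maps $\D$ biholomorphically onto the interior of the Jordan curve $u(S^1)$. If $\zeta\in S^1$ and $u(\zeta)$ is real, then $u(\bar\zeta)=1/u(\zeta)$, so $\zeta=\pm1$. The curve therefore meets $\R$ only in $\pm1$. The three intervals of $\R\setminus\{\pm1\}$ lie in its exterior, because two are unbounded and the third contains $0$. Since $u(0)=i$, the domain $u(\D)$ lies in the upper half plane.
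\end{proof}

\begin{Rem}
Let $k=2$ and $l=3$. The columns of the gauge in \cite[Section 5]{He1} are invariant meromorphic sections of $W^\zeta\otimes K$ and of $W^\zeta$. They have at most simple poles over $z=1$ and over $z=-1$, respectively. In $W_u$ the only such sections are the multiples of
\[\frac{dz}{z^4-1}\mat{1-iu+(1+iu)z\\ iu(1+iu)-iu(1-iu)z}\qquad\text{and}\qquad\frac1{z+1}\mat{1\\-1}.\]
Their determinant is $u^2-1$. Up to a diagonal factor depending only on $\zeta$, that gauge therefore extends to $\overline\D\setminus\{\pm1\}$. By the last theorem of \cite{He1} it cannot extend to $\pm1$.
\end{Rem}

The converse direction is the usual DPW reconstruction. Residue formulas for the area appear already in \cite{He2,HHT}.

\begin{Pro}\label{converse}
Every solution $(u,a)$ of the monodromy problem defines a conformal minimal immersion of $M$, of area
\[A=8\pi kl\,\res_{\zeta=0}\Big(a\,\frac{du}u\Big).\]
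Its bundles $V^\zeta$ are isomorphic to $V_{u(\zeta)}$, compatibly with the connections and with the action of $\Lambda$ and $\sigma$ on homomorphisms. If the solution is symmetric, so is the immersion.
\end{Pro}
\begin{proof}
Over each point of $M$, the fibres of $V_{u(\zeta)}$ form a holomorphic bundle over $\overline\D$. Along $S^1$ it carries the metric of Lemma \ref{unitary}. By the loop group Iwasawa decomposition \cite{DPW}, it has a unimodular holomorphic frame which is unitary along $S^1$. This frame is unique up to a unitary matrix independent of $\zeta$, and locally it can be chosen to depend smoothly on the point.

These frames identify all $V_{u(\zeta)}$ with one hermitian bundle. The connections have a simple pole at $\zeta=0$ and are unitary along $S^1$, so they take the form $\nabla+\zeta^{-1}\Phi-\zeta\Phi^*$. The field $\Phi=(\res_0a)\Psi$ is nilpotent and nowhere zero. At $\zeta=\pm1$ the connections are isomorphic to those of the Lawson surface, hence trivial. So we obtain a minimal immersion. The area formula is \eqref{residue} at $\zeta=0$, where $\dot{\bar\partial}=-\Phi^*$.

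The construction involves no choices. Hence $\Lambda$ and $\sigma$ act by maps which are independent of $\zeta$ and preserve $\nabla$, $\Phi$ and $\Phi^*$. They preserve the metric and $Q$, and they agree with the natural actions up to scalars.

For a symmetric solution, \eqref{etasym} and the identity $a=a^\circ(u)$ on $S^1$ show that $\eta(\zeta)=\eta_{u(\zeta),a(\zeta)}$ satisfies
\[\tau^*\eta(\zeta)=J\eta(-\zeta)J,\qquad\overline{\gamma_0^*\eta(\zeta)}=J\eta(\bar\zeta)J.\]
In the same way it follows that $\tau$ and $\gamma_0$ are isometries, and that $\gamma_0^*Q=\bar Q$.
\end{proof}

\subsection{The accessory parameters}
In this subsection $\Delta$ is the euclidean Laplacian, and $\delta$ denotes a unit point mass.

\begin{Lem}\label{potential}
Let $(u,a)$ be a solution of the monodromy problem, of area $A$. Let $\hat v$ solve
\[\Delta\hat v=\rho(u)|u'|^2-A\delta_0\ \text{ in }\D,\qquad\hat v=0\ \text{ on }S^1.\]
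Then $\partial_\zeta\hat v=2kl\,(a^\circ(u)-a)\,u'/u$. In particular $d\hat v=0$ along $S^1$.
\end{Lem}
\begin{proof}
By the definition of $\rho$ and the area formula, the two sides have the same $\partial_{\bar\zeta}$-derivative as distributions. So their difference $\varphi$ is holomorphic. On $S^1$ the right side vanishes, and $\zeta\partial_\zeta\hat v$ is real. Thus $\zeta\varphi$ is a holomorphic function which is real on $S^1$ and zero at $0$. It vanishes identically.
\end{proof}

For $t>0$, let $\mathcal F_t$ be the set of continuous functions $h\colon\C^*\setminus\{i\}\to[0,\infty)$ which are integrable near $i$ and satisfy
\[\Delta h\le\rho-t\delta_i\]
as distributions on $\C^*$. Finding the smallest element of $\mathcal F_t$ is the obstacle problem for the Hele-Shaw flow with density $\rho$ and source $i$. It involves only the unitary Fuchsian systems \eqref{eta}, and not the minimal surface. The comparison arguments below are those of the theory of quadrature domains \cite{Sa}. For the relation between this flow and holomorphic discs, see \cite{RW}.

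\begin{The}\label{obstacle}
The area $A$ and the accessory parameters $(u,a)$ of $\xi_{k-1,l-1}$ are determined as follows.
\begin{enumerate}
\item $A$ is the largest $t$ for which some $h\in\mathcal F_t$ has $h(1)=0$.
\item $\mathcal F_A$ has a smallest element $v$, and $\Omega=\{v>0\}\cup\{i\}$ is a Jordan domain.
\item $u$ is the conformal map $\D\to\Omega$ with $u(0)=i$ and $u(1)=1$, and
\[a=a^\circ(u)-\frac u{2kl}\,\frac{\partial v}{\partial u}(u).\]
\end{enumerate}
\end{The}
\begin{proof}
By Theorem \ref{existence} and Lemma \ref{potential}, the function $\hat v$ has no critical point in $\D\setminus\{0\}$. It vanishes on $S^1$ and tends to $+\infty$ at $0$. Hence it is positive.

Put $\Omega=u(\D)$. Define $v=\hat v\circ u^{-1}$ on $\Omega$, and $v=0$ elsewhere. In $\Omega$ we have $\partial_uv=2kl(a^\circ-a)/u$, which tends to zero at $\partial\Omega$. So $v$ is $C^1$ away from $i$. Since $\hat v$ and $d\hat v$ vanish on $S^1$, Green's formula on $\D$ gives
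\begin{equation}\label{laplacev}
\Delta v=\rho\chi_\Omega-A\delta_i.
\end{equation}
Thus $v\in\mathcal F_A$ and $v(1)=0$.

Let $t\ge A$ and $h\in\mathcal F_t$, and put $\mathcal G=-\frac1{2\pi}\log|u^{-1}|$ on $\Omega$. The function $h-v-(t-A)\mathcal G$ is superharmonic in $\Omega$ and nonnegative on $\partial\Omega$. So it is nonnegative. For $t=A$ this proves (2) and (3).

For (1), suppose that $t>A$ and $h(1)=0$. As $\Delta h$ is bounded above near $1$, the mean value of $h$ on the disc of radius $r$ about $1$ is $O(r^2)$. On the other hand $u'(1)\neq0$, because $\Omega$ lies in the upper half plane. So $h\ge(t-A)\mathcal G$ forces this mean value to be at least a positive multiple of $r$. This is a contradiction.
\end{proof}

\subsection{Uniqueness}
We use two classical facts about a simply connected surface of Gauss curvature at most $1$, see \cite{Ba,BC}. First, a smooth disc in it of area $m$ and boundary length $L$ satisfies Bol's inequality $L^2\ge m(4\pi-m)$. Second, if the surface has area at most $2\pi$, then its first Dirichlet eigenvalue is at least $2$.

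\begin{The}\label{uniqueness}
Let $(u,a)$ be the solution of Theorem \ref{existence}.
\begin{enumerate}
\item Every other solution of the monodromy problem has strictly larger area.
\item The pair $(u,a)$ is the only symmetric solution.
\end{enumerate}
\end{The}
\begin{proof}
(1) Let $(\tilde u,\tilde a)$ be a solution of area $\tilde A\le A$, and let $\tilde v$ be its function from Lemma \ref{potential}. Put $h=v\circ\tilde u-\tilde v$. By \eqref{laplacev},
\[\Delta h=-(1-\chi_\Omega(\tilde u))\,\rho(\tilde u)|\tilde u'|^2-A\sum_{\tilde u(\zeta)=i}\delta_\zeta+\tilde A\delta_0\le0,\]
where the sum counts multiplicities. Since $h\ge0$ on $S^1$, we have $h\geq0$ on $\D$. At $\zeta=1$ both $h$ and $dh$ vanish, so $h=0$ by Hopf's lemma.

The formula for $\Delta h$ now shows that $\tilde u$ takes the value $i$ exactly once in $\D$, and that $\tilde u(\D)\subset\overline\Omega$. As $\tilde u$ is open, $\tilde u(\D)\subset\Omega$. Moreover $v\circ\tilde u=0$ on $S^1$. Hence $\tilde u\colon\D\to\Omega$ is proper of degree one, and the normalizations give $\tilde u=u$. Finally $\tilde a=a^\circ(u)=a$ on $S^1$, and so everywhere.

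(2) Let $(\tilde u,\tilde a)$ be symmetric, and let $\tilde f$ be its symmetric immersion. By (1) it suffices to prove $\tilde A\le A$. For the rest of the proof $M$ carries the metric of $\tilde f$, and $I(h)=\int_T(|\nabla h|^2-2|h|^2)$.

\emph{Step 1: the sides $e_1$ and $e_2$.} By \eqref{homs}, a nonzero $\sigma$-odd invariant holomorphic map $V^\zeta\to V^{-\zeta}$ is a multiple of $J$, and it requires $\tilde u(\zeta)\tilde u(-\zeta)=1$. But this product is $-1$. Proposition \ref{opposite} therefore gives
\begin{equation}\label{odd}
E(h)\ge2\int|h|^2\qquad\text{for all $\sigma$-odd invariant }h.
\end{equation}
A function on $T$ that vanishes on $e_1$ or on $e_2$ extends by reflection to such an $h$. So it satisfies $I\ge0$.

\emph{Step 2: the side $e_0$.} We use a test function of the kind introduced by Szeg\H o, compare \cite{Ba,PrS}. For $t\le0$, let $2\pi(1+x(t))$ be the area of $\Sigma\cap\{|z|<e^t\}$. By the Cauchy--Schwarz inequality its boundary length satisfies $L^2\le4\pi^2x'$. So Bol's inequality gives $x'\ge1-x^2$.

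Let $\psi>0$ solve $\psi'=-x\psi$. As $t\to-\infty$, it is asymptotic to a multiple of $e^t$. The function $\psi(\log|z|)\,z/|z|$ on $\Sigma$ extends by even reflection to a $\sigma$-odd invariant function. Hence \eqref{odd} yields
\[0\le\int_{-\infty}^0(\psi'^2+\psi^2-2x'\psi^2)\,dt=\int_{-\infty}^0(1-x^2-x')\psi^2\,dt-x(0)\psi(0)^2.\]
It follows that $x(0)\le0$, that is, $\Sigma$ has area at most $2\pi$. Its first Dirichlet eigenvalue is then at least $2$, so $I\ge0$ on functions that vanish on $e_0$. By Lemma \ref{sides}, also $I(h)\ge0$ whenever $\int_Th=0$.

\emph{Step 3: the action on $S^3$.} By Bonnet's theorem, $\tilde f$ is equivariant under an orthogonal action of $G$ on $\R^4$. The maps $\gamma_1$ and $\gamma_2$ preserve the second fundamental form, so they act as reflections in hyperplanes. The map $\gamma_0$ reverses it and acts as a half-turn.

Let $\Pi_j\subset\R^4$ be the tangent plane at $P_j$. On $\Pi_j$, the maps $\gamma_0$ and $\gamma_j$ are reflections in lines at angle $\theta_j$. Both $\gamma_j$ and $(\gamma_0\gamma_j)^2$ fix $\Pi_j^\perp$ pointwise. The two rotations $(\gamma_0\gamma_j)^2$ commute, and one of them has order at least three. Hence $\Pi_1=\Pi_2$ or $\Pi_1\perp\Pi_2$.

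In the first case a nonzero linear function of $\tilde f$ is invariant. As $\tilde f$ is the gauge between $\nabla^{\pm1}$, the trace identifies the parallel maps $V^1\to V^{-1}$ equivariantly with the complex valued linear functions of $\tilde f$. We would get a nonzero invariant map $V_1\to V_{-1}$, which contradicts \eqref{homs}. So $\Pi_1\perp\Pi_2$. In suitable coordinates, $\tilde f=(\tilde f_1,\tilde f_2)$ is then equivariant under the same action as the Lawson embedding $f$.

\emph{Step 4: the area.} Fix $j\in\{1,2\}$ and put $\theta=\theta_j$. Let $\mathcal V$ be the real vector space of all $h\in H^1(T,\C)$ with values in $\R$ on $e_j$ and in $e^{i\theta}\R$ on $e_0$. It contains $f_j$ and $\tilde f_j$. We have $\Delta\tilde f_j=-2\tilde f_j$, and equivariance makes the boundary terms in Green's formula vanish. So $\tilde f_j$ lies in the kernel of the form $I$ on $\mathcal V$.

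Write $h\in\mathcal V$ as $h=h_0+e^{i\theta}h_1$ with real $h_0,h_1$. Then $h_0$ vanishes on $e_0$, $h_1$ vanishes on $e_j$, and
\[I(h)=\cos\theta\;I(h_0+h_1)+(1-\cos\theta)\big(I(h_0)+I(h_1)\big).\]
By Steps 1 and 2, all three terms are nonnegative on the hyperplane $\mathcal V_0=\{\int_T(h_0+h_1)=0\}$.

Suppose that $\tilde f_j\in\mathcal V_0$. Then $I(\Im\tilde f_j)=0$. So $\Im\tilde f_j$ minimizes $I$ among the functions vanishing on $e_j$, and its normal derivative vanishes on $e_0$. By equivariance the normal derivative of $\tilde f_j$ on $e_0$ lies in $ie^{i\theta}\R$, so it vanishes as well. Thus $\Im(e^{-i\theta}\tilde f_j)$ has zero Cauchy data on $e_0$ and vanishes identically. This would place $\tilde f$ in a great sphere, which is impossible.

Hence $\mathcal V=\mathcal V_0\oplus\R\tilde f_j$, and $I\ge0$ on $\mathcal V$. In particular $I(f_1)+I(f_2)\ge0$. Since $|f|=1$ and the Dirichlet integral is conformally invariant, this says $2A\ge2\tilde A$.
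\end{proof}

Theorem \ref{obstacle} does not give closed formulas, since $a^\circ$ is not known explicitly. Theorem \ref{uniqueness} concerns potentials of the form \eqref{eta} with $u$ finite and nonzero. We do not know whether there are nonsymmetric solutions of larger area.

\end{document}
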